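\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}

\newcommand{\RR}{\mathbb{R}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Ric}{Ric}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{fact}{Fact}
\newtheorem*{defi}{Definition}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemm}[equation]{Lemma}

\title[The Bartnik mass of apparent horizons in all dimensions]{Vacuum extensions and the Bartnik mass of apparent horizons in all dimensions}
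\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every time symmetric apparent horizon, of any dimension and topology, connected or not, is also the apparent horizon of a vacuum initial data set that is Schwarzschild outside a compact set and has any prescribed mass above the Penrose bound. This determines the Bartnik mass of all such horizons. We also characterize the horizons of dimension two and three intrinsically. In particular, every closed orientable three-manifold of positive scalar curvature occurs.
\end{abstract}

\maketitle

\section*{Statement of results}

The Riemannian Penrose inequality bounds the mass of a time symmetric initial data set from below by the area of its apparent horizon. One may hope to improve the bound by using the metric of the horizon, its topology, the number of its components, or the absence of matter. We prove that no such improvement exists.

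Let $(\Sigma^n,g)$, $n\geq2$, be a closed Riemannian manifold, possibly disconnected. An \emph{admissible extension} of $(\Sigma,g)$ is a complete connected $(M^{n+1},\gamma)$ with one end, which is asymptotically flat, such that $R_\gamma\geq0$, the boundary is minimal and isometric to $(\Sigma,g)$, and every closed minimal hypersurface in $M$ lies in the boundary. (For $n\geq7$ minimal hypersurfaces are allowed the usual singular set of dimension at most $n-7$.) We call $(\Sigma,g)$ an \emph{apparent horizon} if it has an admissible extension. Its Bartnik mass $m_B(\Sigma,g,H=0)$ is the infimum of the ADM masses of these extensions \cite{Bar89,LM}. Put
\[ m_P(\Sigma,g)=\frac12\Big(\frac{\vol(\Sigma,g)}{\omega_n}\Big)^{\frac{n-1}{n}}, \]
where $\omega_n$ is the volume of the unit $n$-sphere. The Penrose inequality says that $m_B\geq m_P$. It is proved in \cite{HI,Bra} for $n=2$, in \cite{BL} for $n\leq6$, and in the preprint \cite{BZ} for all $n$.

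We call a function $f$ \emph{mean convex} at $x$ if $\tr_\Pi\nabla^2f>0$ for every hyperplane $\Pi\subset T_xM$ contained in $\ker df_x$. At a regular point this means that the level set is strictly mean convex. Our main result is the following.

\begin{theoA}
Let $(\Sigma^n,g)$, $n\geq2$, be any apparent horizon. For every $m>m_P(\Sigma,g)$ it has an admissible extension $(M,\gamma)$ with $R_\gamma\equiv0$ such that
\begin{enumerate}[(i)]
\item $\partial M$ is totally geodesic,
\item outside a compact set, $\gamma$ is the Schwarzschild metric of mass $m$, and
\item $M$ carries a proper smooth function that is constant on $\partial M$ and mean convex at every interior point.
\end{enumerate}
\end{theoA}

Write $\lambda_1(g)$ for the least eigenvalue of $-\Delta_g+\frac12R_g$. For spacetimes of dimension four and five we can say exactly which $(\Sigma,g)$ arise.

\begin{theoB}
Let $n=2$ or $3$. Then $(\Sigma^n,g)$ is an apparent horizon if and only if $\Sigma$ is orientable, $\lambda_1(g)\geq0$, and no component of $(\Sigma,g)$ is flat.
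\end{theoB}

The model for these results is the theorem of Mantoulidis and Schoen \cite{MS}, which gives extensions with $R_\gamma\geq0$ and any mass $m>m_P$ when $\Sigma=\SS^2$ and $\lambda_1(g)>0$. For $\Sigma=\SS^2$ our function in (iii) has no critical points, so their theorem is contained in ours. Chau and Martens \cite{CM} allowed $\lambda_1(g)=0$. Miao and Xie \cite{MX} found scalar flat extensions of nearly optimal mass when $g$ has positive Gauss curvature. Cabrera Pacheco and Miao \cite{CPM} treated metrics of positive scalar curvature on $\SS^3$ and special metrics on $\SS^n$. Li and Mantoulidis \cite{LM} treated all horizon metrics on $\SS^3$. They also computed, in all dimensions, a relaxed mass whose competitors may contain other minimal hypersurfaces. Theorems A and B have the following consequences.

\begin{enumerate}[(a)]
\item In view of the Penrose inequality, $m_B(\Sigma,g,H=0)=m_P(\Sigma,g)$ for every apparent horizon. In \cite{LM} the value of $m_B$ is listed as unknown for disconnected horizons (even for two copies of $\SS^2$), for three-manifolds other than $\SS^3$, and in higher dimensions.
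\item The infimum is unchanged if only vacuum extensions compete. The possibility of vacuum extensions was left open in \cite{MS} and in \cite{LM}.
\item Every closed orientable three-manifold of positive scalar curvature is the apparent horizon of a scalar flat four-manifold. This answers, for $n=3$, the question of Dahl and Larsson \cite{DL} on which manifolds occur. It includes the Poincar\'e sphere, about which Li and Zhang \cite{LZ} asked.
\end{enumerate}

For $n\geq4$ we do not obtain an intrinsic list of horizons as in Theorem B. We do show that a horizon never has a Ricci flat component, and this is why Theorem A needs no non-degeneracy assumption.

Section \ref{sec:blocks} introduces \emph{blocks}, which generalize the collars of \cite{MS} by allowing the topology of the leaves to change. Section \ref{sec:vacuum} turns a block that ends in a round sphere into a vacuum extension. The problem is then to find blocks across which the volume barely grows. For $n=2$ we write them down explicitly in Section \ref{sec:merging}. For $n\geq3$ we extract some block from a given extension in Section \ref{sec:exterior}. In Section \ref{sec:ballast} we add the same large volume to both of its ends and scale it down. Section \ref{sec:three} completes the proof of Theorem B.

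\section{Mean convex blocks}\label{sec:blocks}

Let $\sM_+(\Sigma)$ be the set of metrics with $\lambda_1>0$. Two metrics are \emph{isotopic} if they lie in the same path component of $\sM_+$. For a positive function $u$ put $P(g,u)=R_g-2u^{-1}\Delta_gu$. Integration by parts gives
\begin{equation}\label{eq:P}
\int\varphi^2P(g,u)\leq\int2|\nabla\varphi|^2+R_g\varphi^2
\end{equation}
for all $\varphi$, and $P(g,u)=2\lambda_1(g)$ for a first eigenfunction on a connected $\Sigma$. So $g\in\sM_+$ if and only if $P(g,u)>0$ for some $u$.

The leaves of $\gamma=u^2dt^2+g_t$ have second fundamental form $A=\dot g_t/2u$ and mean curvature $H=\tr A$, and
\begin{equation}\label{eq:R}
R_\gamma=P-Q,\qquad P=P(g_t,u),\qquad Q=2u^{-1}\partial_tH+H^2+|A|^2.
\end{equation}
If the lapse $u$ is replaced by $uw$, then $H$ becomes $H/w$ and the scalar curvature becomes
\begin{equation}\label{eq:lapse}
\big(P-2w^{-1}\cD w\big)-\big(w^{-2}Q-2Hu^{-1}w^{-3}\partial_tw\big),
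\end{equation}
where $\cD=\Delta_{g_t}+2\nabla\log u\cdot\nabla$ acts along the leaves. The two brackets are the new $P$ and $Q$.

Call $f$ \emph{$n$-convex} if $\tr_\Pi\nabla^2f>0$ for all hyperplanes $\Pi$. We will use three elementary facts.

\begin{fact}
Mean convexity and $n$-convexity hold on open sets, and on compact sets they persist under $C^2$ small changes of $f$ and $C^1$ small changes of $\gamma$. For $\Pi\subset\ker df$, passing to $e^{2\psi}\gamma$ replaces $\tr_\Pi\nabla^2f$ by $e^{-2\psi}(\tr_\Pi\nabla^2f+n\langle\nabla\psi,\nabla f\rangle)$.
\end{fact}

\begin{fact}
If $f$ is mean convex on a compact set, then $e^{Cf}$ is $n$-convex there for large $C$, because $\tr_\Pi\nabla^2e^{Cf}=Ce^{Cf}(\tr_\Pi\nabla^2f+C|df|_\Pi|^2)$. A regularized maximum of two $n$-convex functions is $n$-convex.
\end{fact}

Call a closed set $Z$ \emph{weakly minimal} at $x\in Z$ if no function that is mean convex at $x$ has a local maximum on $Z$ at $x$. Such sets were studied by White \cite{Whi16}.

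\begin{fact}
Let $\mu$ be a finite measure on the bundle of hyperplanes, let $Z$ be the projection of its support, and let $x\in Z$. If $\int\tr_\Pi\nabla^2F\,d\mu=0$ for all $F$ supported near $x$, then $Z$ is weakly minimal at $x$. This applies in particular to minimal hypersurfaces.
\end{fact}

To see the last one, suppose that $f$ violates the conclusion. Replacing $f$ by $e^{Cf}-d(x,\cdot)^4$, we may assume that it is $n$-convex near $x$ and that the maximum is strict. Let $\zeta$ be smooth and convex, zero up to a value slightly below $f(x)$, and with $\zeta'>0$ afterwards. Then $\zeta(f)$ can be cut off near the boundary of a small ball about $x$ without changing it near $Z$ inside the ball. The resulting $F$ has $\int\tr_\Pi\nabla^2F\,d\mu>0$, a contradiction.

The next lemma is the usual smoothing of corners (cf.\ \cite{Mia}), done by Perelman's cubic interpolation so as to keep track of mean convexity.

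\begin{lemm}[Gluing lemma]\label{lem:glue}
Let $(W_\pm,\gamma_\pm)$ induce the same metric on a common closed boundary hypersurface $S$, with normal $\nu$ pointing from $W_-$ to $W_+$. Let $f_\pm$ be functions on $W_\pm$ that are constant on $S$. Suppose that along $S$ we have $R_{\gamma_\pm}>0$, $\partial_\nu f_\pm>0$, and $H_->H_+>0$. After adding a constant to $f_+$, the metrics and functions can be changed in an arbitrarily thin neighborhood of $S$ so that they are smooth on $W_-\cup W_+$, and so that in this neighborhood $R>0$ and $f$ is mean convex without critical points.
\end{lemm}

\begin{proof}
Let $s$ be the signed distance from $S$, and assume that $f_\pm=0$ on $S$. For large $C$ the functions $e^{Cf_\pm}-1$ and $a_\pm(e^{Cs}-1)$, $a_\pm>0$, are $n$-convex near $S$. Take $a_-$ large and $a_+$ small, so that the second is less than the first at points of $W_\pm\setminus S$ near $S$. Add a small positive constant to the second, take a regularized maximum, and undo the exponential. This makes $f_\pm$ increasing functions of $s$ near $S$. After adding a constant to $f_+$ they can be joined to a smooth function of $s$ with positive derivative. It remains to smooth $ds^2+g_s$ so that $R>0$ and the leaves have $H>0$.

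On $[-\eps,\eps]$ replace $g_s$ by the cubic polynomial in $s$ with the same values and first derivatives at $\pm\eps$. Let $\dot g_\pm$ be the one-sided derivatives at $0$ of the original family. The new family is $g_0+O(\eps)$ in $C^2(S)$, its first derivative is within $O(\eps)$ of a convex combination of $\dot g_\pm$, and its second derivative is $(\dot g_+-\dot g_-)/2\eps+O(1)$. So for small $\eps$ we have $H>0$, and $R=(H_--H_+)/\eps+O(1)>0$ by \eqref{eq:R}. Finally mollify in $s$ near $\pm\eps$. Then $g_s$, its tangential derivatives and $\dot g_s$ converge uniformly, while $\ddot g_s$ is an average of nearby values up to $o(1)$. Since $R$ is affine in $\ddot g_s$, both inequalities survive.
\end{proof}

\begin{defi}
A \emph{block} from $(\Sigma_0,g_0)$ to $(\Sigma_1,g_1)$ is a compact $(W^{n+1},\gamma)$ with a smooth function $f$ such that:
\begin{enumerate}[(I)]
\item $\partial W$ is the disjoint union of a \emph{bottom} isometric to $(\Sigma_0,g_0)$ and a \emph{top} isometric to $(\Sigma_1,g_1)$;
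\item $R_\gamma>0$, the bottom is minimal, and $g_1\in\sM_+$;
\item $f=0$ and $\nabla f$ points strictly inward on the bottom, while $f=1$ and $\nabla f$ points strictly outward on the top;
\item the level sets of $f$ have $H\geq0$ with respect to $\nabla f$ at regular points, and $f$ is mean convex at its critical points.
\end{enumerate}
\end{defi}

We do not require $f\geq0$. Since $f$ has no interior local maximum, each component of $W$ meets the top. Near regular points we write $\gamma=u^2dt^2+g_t$ with $t=f$ and $u=|\nabla f|^{-1}$. On the bottom $\partial_tH\geq0$, so $P\geq R_\gamma>0$ there, and automatically $g_0\in\sM_+$.

By a small perturbation near its critical set we may take $f$ to be Morse. By (IV) all indices are then at most $n-1$. Looking at the stable manifolds, we obtain:
\begin{equation}\label{eq:flow}
\begin{gathered}
\text{outside finitely many submanifolds of dimension $\leq n-1$,}\\
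\text{the flow of $\nabla f$ carries every point of $W$ to the top.}
\end{gathered}
\end{equation}

The first examples of blocks are the collars of \cite[\S1]{MS}.

\begin{lemm}[Collar lemma]\label{lem:collar}
Suppose that $g_0,g_1\in\sM_+(\Sigma)$ are isotopic, and that each component has at least as much volume for $g_1$ as for $g_0$. Then there is a block $\Sigma\times[0,1]$ from $g_0$ to $g_1$ with $f=t$ and with $P>0$ on the top.
\end{lemm}

\begin{proof}
Work on one component. Take a smooth path $g_t$ in $\sM_+$ that is constant near its ends, and rescale it so that the volume is nondecreasing. By Moser's argument, after pulling back by diffeomorphisms, $\tr_{g_t}\dot g_t$ is constant in space and hence nonnegative. Let $u_t>0$ be a smooth family of first eigenfunctions \cite[Appendix A]{MS}. By \eqref{eq:R}, the metric $L^2u_t^2dt^2+g_t$ has $R=2\lambda_1(g_t)+O(L^{-2})$, which is positive for large $L$.
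\end{proof}

\begin{lemm}[Stacking lemma]\label{lem:stack}
If there are blocks from $g_0$ to $g_1$ and from $g_1$ to $g_2$, then there are blocks from $g_0$ to $cg_2$ with $c$ arbitrarily close to $1$.
\end{lemm}

\begin{proof}
Let $\zeta$ be nondecreasing and zero near $0$, with $\zeta(1)=\zeta'(1)=1$. Multiply the first metric by $e^{2\eps\zeta(f)}$ and the second by $e^{2\eps+2\eps'f}$, where $0<\eps'\ll\eps\ll1$. The scalar curvatures stay positive, (IV) is preserved, and $H_->H_+>0$ on the common boundary. Apply Lemma \ref{lem:glue} and rescale $f$.
\end{proof}

Stacking creates no critical points. By stacking a collar on a block we can always arrange that $P>0$ on the top.

\section{Gluing Schwarzschild regions in vacuum}\label{sec:vacuum}

Let $\sM_*(\Sigma)\supset\sM_+(\Sigma)$ be the set of metrics with $\lambda_1\geq0$ and no Ricci flat component. On a connected manifold that is not Ricci flat, the derivative of $\lambda_1$ in the direction $h=-\Ric_g$ is positive \cite[Lemma 2.1]{LM}.

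It follows that for $g\in\sM_*$, all metrics $g'\in\sM_+$ sufficiently close to $g$ are isotopic. Indeed, fix a small $s_0>0$. On each component $\lambda_1$ increases along $g'+sh$, $0\leq s\leq s_0$, and the segment from $g'+s_0h$ to $g+s_0h$ lies in the open set $\sM_+$. We denote this isotopy class by $[g]$. The goal of this section is the following.

\begin{theo}\label{thm:extend}
Let $g\in\sM_*(\Sigma)$. Suppose that there is a block from $(\Sigma,g_0)$ to $(\SS^n,g_1)$, where $g_0\in[g]$ gives each component more volume than $g$ does, and $g_1$ is isotopic to a round metric. Then for every $m>m_P(\SS^n,g_1)$, there is a scalar flat admissible extension of $(\Sigma,g)$ satisfying (i)--(iii) of Theorem A. If the function on the block has no critical points, neither does the function in (iii).
\end{theo}

Mean convexity degenerates at the horizon, so we first solve $R=0$ there by hand. We use Bartnik's parabolic equation for the lapse \cite{Bar93}, which was applied to horizons in \cite{Smi,MX}. The substitution $s=t^2$ below comes from \cite{CM}.

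\begin{lemm}\label{lem:boundary}
Let $g\in\sM_*(\Sigma)$. There is a smooth path $g_t$ starting at $g$, with $g_t\in\sM_+$ for $t>0$, such that for every small $\delta>0$ some smooth metric $u^2dt^2+g_t$ on $\Sigma\times[0,\delta]$ has the following properties:
\begin{enumerate}[(i)]
\item $A=0$ at $t=0$, and $H>0$ for $t>0$;
\item $R\geq0$, with $R=0$ for $t\leq\delta/2$ and $R>0$ at $t=\delta$.
\end{enumerate}
\end{lemm}

\begin{proof}
We may assume that $\Sigma$ is connected. Write $a\sim t^j$ if $t^{-j}a$ is smooth and positive up to $t=0$.

If $\lambda_1(g)>0$, put $j=0$ and $g(s)=g$. Otherwise put $j=2$, and let $g(s)$ be the path $g-s\Ric_g$, rescaled and pulled back so that its volume form is constant. Let $u$ be $L$ times a smooth family of positive first eigenfunctions of $g(t^2)$. The metric $\gamma_0=u^2dt^2+g(t^2)$ has $H=0$, $P=2\lambda_1(g(t^2))\sim t^j$, and $Q=O(t^2/L^2)$. So $R_{\gamma_0}\sim t^j$ for large $L$.

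Put $g_t=e^{2\psi}g(t^2)$. By \eqref{eq:R}, the scalar curvature of $u^2dt^2+g_t$ is
\[ R=R_{\gamma_0}-2nu^{-2}\partial_t^2\psi+\mathcal E(t,x,\psi,\partial_t\psi,\partial_x\psi,\partial_x^2\psi), \]
where $\mathcal E$ is smooth and vanishes when $\psi\equiv0$. Hence $R=0$ can be solved recursively by a formal power series $\psi$ in $t$, whose first term is a positive function times $t^{j+2}$. Borel's lemma gives a smooth $\psi$ for which
\[ R=O(t^\infty),\qquad H=nu^{-1}\partial_t\psi\sim t^{j+1},\qquad P\sim t^j. \]
In particular $g_t\in\sM_+$ for small $t>0$.

By \eqref{eq:lapse}, the lapse $uw$ gives a scalar flat metric exactly when
\begin{equation}\label{eq:parabolic}
2Hu^{-1}\partial_tw=2w^2\cD w-P\,(w^3-w)-Rw.
\end{equation}
Put $E(t)=\int_0^t\max_\Sigma(u|R|/2H)$, so that $E=O(t^\infty)$. Since $P\geq0$, the functions $e^{E}$ and $e^{-E}$ are a supersolution and a subsolution on some interval $(0,\delta_0]$. The solution with $w=1$ at $t=\tau>0$ lies between them, so by the Krylov--Safonov and Schauder estimates it exists up to $\delta_0$. Letting $\tau\downarrow0$ we obtain a solution on $(0,\delta_0]$ with $|\log w|\leq E$.

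In a time variable $t'$ with $\partial_{t'}=t^{j+1}\partial_t$, equation \eqref{eq:parabolic} is uniformly parabolic on a half-infinite interval, and all derivatives of its coefficients are bounded. So all $(t',x)$ derivatives of $w$ are bounded. On unit $t'$ intervals $t$ varies by a bounded factor, so by interpolation all these derivatives of $w-1$ are $O(t^\infty)$. The same is then true of the $(t,x)$ derivatives. Thus $w$ is smooth up to $t=0$.

Replace $u$ by $uw$. Now $R=0$, (i) holds, and still $Q=P\sim t^j$. Finally multiply the lapse by a nondecreasing function of $t$ that equals $1$ on $[0,\delta/2]$ and exceeds $1$ at $\delta$. Then \eqref{eq:lapse} gives (ii).
\end{proof}

Away from the horizon we trade matter for gravitational waves of high frequency. This idea goes back to Burnett \cite{Bur}. Lohkamp \cite{Loh} showed that scalar curvature can be decreased by $C^0$ small changes, and Wan \cite{Wan} approximates metrics with $R\geq0$ by scalar flat ones with locally bounded first derivatives. Here we need an exact solution that is compactly supported and creates no minimal hypersurface. We get it by polarizing the waves along the level sets of $f$.

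\begin{lemm}[Vacuum lemma]\label{lem:vacuum}
Let $\Omega$ be a compact connected smooth domain in the interior of $(M^{n+1},\gamma)$. Suppose that $R_\gamma\geq0$, that $K=\spt R_\gamma\subset\Int\Omega$, and that $f$ is mean convex on $\Omega$. Then there is a smooth scalar flat metric, equal to $\gamma$ outside $\Omega$, for which $f$ is mean convex on $\Omega$.
\end{lemm}

\begin{proof}
Assume that $K\neq\emptyset$. Fix $p>n+1$, $\alpha\in(0,1)$, and a cutoff $\chi\in C_c^\infty(\Int\Omega)$ equal to $1$ near $K$. Let
\[ \cB=\{\sigma\in C^{2,\alpha}(\Omega):\ \spt\sigma\subset\spt d\chi,\ \|\sigma\|_{C^{2,\alpha}}\leq\eta\}. \]
Since $R_\gamma$ is not constant on $\Omega$, the adjoint $L^*$ of the linearized scalar curvature has trivial kernel there \cite[Proposition 2.3]{Cor}. Corvino's theorem \cite[Theorem 1]{Cor} (see also \cite[\S3]{CEM}) then says the following. For small $\eta$ there is a continuous map $\sigma\mapsto\gamma_\sigma$ from $\cB$ to $C^{4,\alpha}$ metrics with
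\[ \gamma_0=\gamma,\qquad R_{\gamma_\sigma}=R_\gamma+\sigma,\qquad\gamma_\sigma=\gamma\text{ outside }\Omega, \]
and $\gamma_\sigma$ is smooth when $\sigma$ is. The solution is constructed as $\gamma+\rho L^*\phi$ with a fixed weight $\rho$, smooth and positive in $\Int\Omega$. Thus $\phi$ solves an elliptic equation of fourth order, and $\gamma_\sigma$ is $C^{l+2,\alpha}$ in $\Int\Omega$ whenever $\sigma$ is $C^{l,\alpha}$. We fix $\eta$ so small that the $\gamma_\sigma$ are close to $\gamma$ in $C^{4,\alpha}$ and $f$ is uniformly mean convex for them. All estimates below are uniform in $\sigma\in\cB$.

\emph{Step 1: oscillation.} The Hessian of $f$ is nonzero at critical points, so the critical set has measure zero. Given $\eps>0$, Vitali's theorem therefore provides a smooth $a\geq0$ with $a^2\leq R_\gamma$ and $\|R_\gamma-a^2\|_{L^p}<\eps$, supported in finitely many disjoint closed balls in $\{R_\gamma>0,\ df\neq0\}$.

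On each ball fix two independent smooth sections of $\ker df$, and orthonormalize them with respect to $\gamma_\sigma$ to get $e_1,e_2$. Write $\gamma_\sigma=u^2dt^2+g_t$ locally, with $t=f$. Define symmetric trace free endomorphisms
\begin{gather*}
E_1=e_1\otimes e_1-e_2\otimes e_2,\qquad E_2=e_1\otimes e_2+e_2\otimes e_1,\\
B=\sqrt2\,k^{-1}au\,\big(\cos(kf)E_1+\sin(kf)E_2\big),
\end{gather*}
where $k$ is large. Consider $\gamma_\sigma(e^B\cdot,\cdot)=u^2dt^2+g_t(e^B\cdot,\cdot)$. Since $\det e^B=1$, it has the same $u$ and $H$ as $\gamma_\sigma$. The phase is constant on leaves, so $P$ changes by $O(1/k)$. The second fundamental form changes by $\partial_tB/2u+O(1/k)$, so $|A|^2$ changes by $a^2+X+O(1/k)$, where
\[ X=\sqrt2\,a\,\big\langle A,\cos(kf)E_2-\sin(kf)E_1\big\rangle. \]
The function $\psi=u^2X/(2nk^2)$ is $O(1/k)$ in $C^1$ and satisfies $-2n\Delta\psi=X+O(1/k)$. By \eqref{eq:R} and the conformal change formula, the $C^{3,\alpha}$ metric $\hat\gamma_\sigma=e^{2\psi}\gamma_\sigma(e^B\cdot,\cdot)$ has
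\[ R_{\hat\gamma_\sigma}=\sigma+q,\qquad q=R_\gamma-a^2+O(1/k),\qquad\spt q\subset K. \]
Moreover $|\nabla B|\leq Ca+O(1/k)$, with $C$ a dimensional constant. So we may fix $k$, depending on $a$, with three properties. First, $\|q\|_{L^p}<2\eps$. Second, $\tr_\Pi\nabla^2f$ has changed by less than $\eps$ for $\Pi\subset\ker df$. Third, $\hat\gamma_\sigma$ is uniformly equivalent to $\gamma$ and bounded in $C^1$, \emph{independently of $\eps$}.

\emph{Step 2: correction.} Put $c_n=4n/(n-1)$, and take all operators with respect to $\hat\gamma_\sigma$. By the third property, the $W^{2,p}$ estimate for the Dirichlet Laplacian on $\Omega$ holds with a constant independent of $\eps$. So for small $\eps$ there is a unique solution of
\[ -c_n\Delta v+q(1+v)=0\text{ in }\Omega,\qquad v=0\text{ on }\partial\Omega, \]
and $\|v\|_{C^1}\leq C\|v\|_{W^{2,p}}\leq C\eps$. Since $\chi=1$ near $\spt q$,
\begin{gather*}
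(-c_n\Delta+R_{\hat\gamma_\sigma})(1+\chi v)=(\sigma-T\sigma)(1+\chi v),\\
T\sigma:=c_n\,\frac{2\langle\nabla\chi,\nabla v\rangle+v\Delta\chi}{1+\chi v}.
\end{gather*}
Outside $K$ we have $\hat\gamma_\sigma=\gamma_\sigma$ and $v$ is harmonic, so interior estimates give $\|T\sigma\|_{C^{3,\alpha}}\leq C\eps$. The map $T$ is continuous into $C^0$, and hence into $C^{2,\alpha}$ by this bound. For small $\eps$ it is therefore a continuous map $\cB\to\cB$ with precompact image. By Schauder's theorem it has a fixed point $\sigma$.

If $\sigma$ is $C^{l,\alpha}$, then $\gamma_\sigma$ is $C^{l+2,\alpha}$ near $\spt d\chi$, and so $\sigma=T\sigma$ is $C^{l+1,\alpha}$. Hence $\sigma$ is smooth, and so are $\gamma_\sigma$, $\hat\gamma_\sigma$ and $v$. The metric $(1+\chi v)^{4/(n-1)}\hat\gamma_\sigma$ is scalar flat and equals $\gamma$ outside $\Omega$. Since $\|v\|_{C^1}\leq C\eps$, the function $f$ remains mean convex when $\eps$ is small.
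\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extend}]
Take the collar of Lemma \ref{lem:boundary}, with $\delta$ so small that $g_\delta\in[g]$ and each component has less volume for $g_\delta$ than on the bottom of the given block. Lemmas \ref{lem:collar} and \ref{lem:stack} give a block from $g_\delta$ to a round sphere whose radius $r_0$ satisfies $r_0^{n-1}<2m$. Multiply its metric by $e^{2\eps f}$, with $\eps>0$ small enough to preserve this inequality and $R>0$. Now $f$ is mean convex everywhere, and the bottom has arbitrarily small positive mean curvature. Lemma \ref{lem:glue} attaches the block to the collar.

On $\SS^n\times[r_0,\infty)$, with $g_*$ the unit round metric, consider
\[ \frac{dr^2}{1-2\mu(r)r^{1-n}}+r^2g_*. \]
This metric has $R=2n\mu'r^{-n}$ and $H=\frac nr(1-2\mu r^{1-n})^{1/2}$. Choose $\mu$ nondecreasing, with $2\mu<r^{n-1}$, $\mu'(r_0)>0$, and $\mu=m$ for large $r$. If $2\mu(r_0)$ is close enough to $r_0^{n-1}$, then Lemma \ref{lem:glue} attaches this end, with the function $r$, to the top of the block.

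The scalar curvature of the resulting connected manifold $M$ is nonnegative and has compact support in the interior. Lemma \ref{lem:vacuum} removes it, and (i)--(iii) hold.

Finally, let $S$ be a closed minimal hypersurface that meets $\Int M$. If $S$ meets the open collar, then $\max_Sf>f|_{\partial M}$. Otherwise $S\cap\Int M$ is compact. In both cases $f|_S$ has a local maximum in $\Int M$, which is impossible. So $M$ is admissible.
\end{proof}

\section{Merging horizons}\label{sec:merging}

A connected sum of surfaces is a surgery of codimension two, so the construction of Gromov and Lawson \cite{GL} cannot be used to merge two-spheres. Instead we deform the spheres into thin needles and join them tip to tip. The blocks that do this are boundaries of thin disk bundles. Their positive scalar curvature is an instance of the phenomenon used in \cite{Wie} for circle actions with a fixed set of codimension two.

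Let $X$ be a Riemannian manifold. Let $\Phi$ be a function on $X$ such that $\{\Phi\geq0\}$ is compact, $\Phi$ is smooth near this set, and $0$ is a regular value of $\Phi$ and of $\Phi|_{\partial X}$. Consider the hypersurface
\[ W_\eps=\{(x,y)\in X\times\RR^2:\ \Psi=0\},\qquad\Psi=|y|^2-\eps\Phi(x). \]
On $W_\eps$ we have $|\nabla\Psi|^2=\eps N$, where $N=4\Phi+\eps|\nabla\Phi|^2>0$. Put $S=\nabla^2\Psi=(-\eps\nabla^2\Phi)\oplus2I$. The second fundamental form $A$ of $W_\eps$ satisfies
\begin{align*}
&|\nabla\Psi|^4\big((\tr A)^2-|A|^2\big)\\
&\quad=|\nabla\Psi|^2\big((\tr S)^2-|S|^2\big)-2(\tr S)\,S(\nabla\Psi,\nabla\Psi)+2|S\nabla\Psi|^2\\
&\quad=\eps N(8-8\eps\Delta\Phi)-16\eps\Phi(4-\eps\Delta\Phi)+32\eps\Phi+O(\eps^3)\\
&\quad=8\eps^2\big(|\nabla\Phi|^2-2\Phi\Delta\Phi\big)+O(\eps^3).
\end{align*}
The ambient Ricci curvature in the normal direction is $O(\eps/N)$. So the Gauss equation gives
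\begin{equation}\label{eq:thinR}
N^2R_{W_\eps}=16\Phi^2R_X+8\big(|\nabla\Phi|^2-2\Phi\Delta\Phi\big)+O(\eps).
\end{equation}
A function $f$ on $X$, viewed as a function on $W_\eps$, has Hessian
\begin{equation}\label{eq:thinH}
\nabla^2_{W_\eps}f=\big(\nabla_X^2f+N^{-1}\langle\nabla f,\nabla\Phi\rangle\,S\big)\big|_{TW_\eps}.
\end{equation}
Suppose that $df\neq0$ on $T_xX$. A hyperplane $\Pi\subset T_{(x,y)}W_\eps$ on which $df$ vanishes has codimension one in $\ker df_x\oplus\RR^2$. Therefore, for small $\eps$,
\begin{equation}\label{eq:trace}
\tr_\Pi S\geq2-O(\eps)\geq1.
\end{equation}

\begin{lemm}[Merging lemma]\label{lem:merge}
Let $X=[0,1]\times\RR^{n-1}$ be flat, with coordinates $(t,z)$, and let $\Phi$ be as above. Suppose that $\Phi(1,\cdot)$ has negative definite Hessian, and that on $\{\Phi\geq0\}$
\[ \Delta\Phi<0,\qquad\partial_t\Phi\geq0,\qquad\partial_t\Phi|_{t=0}=0. \]
Then for small $\eps$, $W_\eps$ with $f=t$ is a block whose top is a strictly convex sphere in $\RR^{n+1}$.
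\end{lemm}

\begin{proof}
The function $|\nabla\Phi|^2-2\Phi\Delta\Phi$ is positive on the compact set $\{\Phi\geq0\}$, so $R>0$ by \eqref{eq:thinR}. By \eqref{eq:thinH} and \eqref{eq:trace}, $\tr_\Pi\nabla^2_{W_\eps}t$ has the sign of $\partial_t\Phi$ for $\Pi\subset\ker dt$. Thus $H\geq0$ and the bottom is minimal. At a critical point of $t$ on $W_\eps$ we have $\Phi=0$ and $\nabla_z\Phi=0$. Such a point is interior and has $\partial_t\Phi>0$, so $t$ is mean convex there. The top is a regular level set of a function with positive definite Hessian.
\end{proof}

\begin{theo}\label{thm:two}
Let $\Sigma$ be a disjoint union of $k$ two-spheres, and let $\lambda_1(g)\geq0$. Then the conclusion of Theorem A holds whenever $16\pi m^2>\vol(\Sigma,g)$. If $k=1$, the function in (iii) has no critical points.
\end{theo}

\begin{proof}
Spheres are not flat, so $g\in\sM_*$. Let $a_1,\dots,a_k$ be the areas of the components. Choose $-1=z_0<z_1<\dots<z_k=1$ so that the integrals $\int_{z_{j-1}}^{z_j}\sqrt{1-z^2}\,dz$ are proportional to the $a_j$. Put
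\[ \Phi(t,z)=1-z^2-\delta\sum_{j=1}^{k-1}\frac1{t^2+(z-z_j)^2}. \]
Each summand is subharmonic away from its pole, so $\Delta\Phi<0$. If $k\geq2$ then $\partial_t\Phi>0$ for $t>0$, and if $k=1$ then $\Phi$ does not depend on $t$. The function $\Phi(0,\cdot)$ is strictly concave on each of the $k$ intervals into which the poles divide $\RR$, and for small $\delta$ it has two simple zeros in each. Likewise $\Phi(1,\cdot)$ is strictly concave with two simple zeros. So Lemma \ref{lem:merge} gives a block from $k$ spheres to one, without critical points if $k=1$.

The surface $|y|^2=\eps\phi(z)$ has area $2\pi\sqrt\eps\int_{\{\phi>0\}}(\phi+\eps\phi'^2/4)^{1/2}dz$. Fix $c>1$, take $\delta$ and then $\eps$ small, and rescale the block. We can arrange that the $j$-th bottom sphere has area in $(a_j,ca_j)$ and that the top has area less than $c\sum a_j$. The space $\sM_+(\SS^2)$ is path connected \cite[Proposition 1.1]{MS}. So Theorem \ref{thm:extend} applies when $c$ is close enough to $1$.
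\end{proof}

\section{The exterior of an apparent horizon}\label{sec:exterior}

In this section $(M,\gamma)$ is an arbitrary admissible extension of $(\Sigma,g)$. We prove a converse to Theorem \ref{thm:extend}, without control of the volumes.

\begin{theo}\label{thm:converse}
If $(\Sigma,g)$ is an apparent horizon, then $\Sigma$ is orientable, $g\in\sM_*$, and there is a block from a metric in $[g]$ to a metric on $\SS^n$ that is isotopic to a round one.
\end{theo}

The principle that a manifold without minimal hypersurfaces carries a mean convex function is due to Gromov \cite{Gro}. We prove the version we need by a duality argument in the style of Harvey and Lawson \cite{HL}. We rely on the following theorem of White \cite[\S11]{Whi00}: if $K_t$ is the level set flow of a compact region with smooth strictly mean convex boundary, then the boundary of $K_\infty=\bigcap_tK_t$ is empty or a closed minimal hypersurface with singular set of dimension at most $n-7$.

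\begin{lemm}[Barrier lemma]\label{lem:barrier}
A compact set $Z\subset M$ that is weakly minimal at each of its points in $\Int M$ is contained in $\partial M$.
\end{lemm}

\begin{proof}
Attach a compact manifold $F$ to $M$ along $\Sigma$, for example a copy of $M$ with its end capped off, and extend $\gamma$ smoothly. Since $\Sigma$ is minimal, $Z'=Z\cup F$ is weakly minimal at all its points.

We claim that a smooth compact mean curvature flow that is initially disjoint from $Z'$ stays disjoint from it. The distance $d$ to the moving hypersurface is smooth where it is small and positive, and there $\partial_td-\Delta d\geq-Cd$ for some $C>0$. Suppose that $e^{2Ct}\min_{Z'}d$ falls to a very small positive value, and consider the first time at which it does. At a minimum point $\partial_td\leq-2Cd$, so $\Delta d<0$. Then $-d$ is mean convex at a point where it is maximal on $Z'$. This contradiction proves the claim.

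The level set flow is the largest family of closed sets with this avoidance property. So if $K\supset Z'$ is bounded by a large coordinate sphere, then $Z'\subset K_\infty$. By White's theorem and admissibility, $\partial K_\infty\subset\partial M$. As $\Int M$ is connected and unbounded, it does not meet $K_\infty$.
\end{proof}

The next step follows Galloway \cite{Gal}.

\begin{lemm}\label{lem:cmc}
Each component of $\Sigma$ has a collar on which $\gamma=u^2dt^2+g_t$, $0\leq t\leq\delta_0$, and the leaves have constant mean curvature $H(t)$, with $H(t)>0$ for $t>0$. Moreover $g\in\sM_*$.
\end{lemm}

\begin{proof}
Let $\Sigma'$ be the normal graph of a small positive function over the component. Then $\Sigma'$ cannot have $H\leq0$ everywhere, with $\nu$ pointing away from $\Sigma$. Indeed, suppose it does, and let $Z$ be the region under the graph. If $f|_Z$ has a local maximum on $\Sigma'$, then at that point $\tr_{T\Sigma'}\nabla^2f=\Delta_{\Sigma'}f+H\partial_\nu f\leq0$. So $Z$ contradicts Lemma \ref{lem:barrier}.

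In particular the Jacobi operator $J$ is nonnegative. Hence the map $(\psi,c)\mapsto(J\psi-c,\int\psi)$, $c\in\RR$, is injective, and so invertible. The preimage of $(0,1)$ has $\psi>0$: it is a first eigenfunction if $J$ has a kernel, and a multiple of $J^{-1}1$ otherwise. The implicit function theorem gives the foliation, and $H(t)>0$ by the first paragraph.

At $t=0$ we have $P\geq2H'(0)/u\geq0$ by \eqref{eq:R}, so $\lambda_1(g)\geq0$ by \eqref{eq:P}. By Lemma \ref{lem:ricci} in the appendix, the component is not Ricci flat.
\end{proof}

Fix a large $r$, so that $|x|^2$ is $n$-convex for $|x|\geq r-1$ and the metric of the coordinate sphere $S_r$ is isotopic to a round one. Let $\Sigma_\delta$ be the union of the leaves $\{t=\delta\}$, and let $X_\delta$ be the compact region between $\Sigma_\delta$ and $S_r$.

\begin{lemm}\label{lem:function}
For some $\delta\in(0,\delta_0)$ there is an $n$-convex function on $X_\delta$ that vanishes on $\Sigma_\delta$.
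\end{lemm}

\begin{proof}
Suppose not, and fix $\delta$. The functions $\Pi\mapsto\tr_\Pi\nabla^2F$ with $F|_{\Sigma_\delta}=0$ form a linear space of continuous functions on the compact bundle of hyperplanes over $X_\delta$. This space misses the open cone of positive functions. By the Hahn--Banach theorem it is annihilated by a probability measure. The projection $Z_\delta$ of its support is weakly minimal at all its points outside $\Sigma_\delta$.

The set $Z_\delta$ is not contained in $\Sigma_\delta$, as we see by taking $F=e^{C(t-\delta)}-1$ near $\Sigma_\delta$. It is then not contained in $\{t<\delta_0\}$ either, for otherwise the mean convex function $t$ would have a maximum on $Z_\delta$ outside $\Sigma_\delta$.

Let $Z$ be a Hausdorff limit of the $Z_\delta$ as $\delta\downarrow0$. It meets $\Int M$. It is weakly minimal there, because a local maximum on $Z$ can be made strict and then gives nearby local maxima on $Z_\delta$. This contradicts Lemma \ref{lem:barrier}.
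\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
Let $F$ be the function of Lemma \ref{lem:function}. On $\Sigma_\delta$ we have $H\partial_\nu F=\tr_{T\Sigma_\delta}\nabla^2F>0$, so $\partial_\nu F>0$. On $\{r-1\leq|x|\leq r\}$ replace $F$ by a regularized maximum of $F$ and $C(|x|^2-(r-\frac12)^2)$ with $C$ large. Now $F$ is constant on $S_r$, with outward gradient.

Solve $\Delta v=-1$ on $X_\delta$ with $v=0$ on $\Sigma_\delta$ and $v=-C$ on $S_r$. By Hopf's lemma, $\partial_\nu v<0$ on $\Sigma_\delta$ if $C$ is large. Give $X_\delta$ the metric $(1+\eps v)^{4/(n-1)}\gamma$ with $\eps>0$ small. Then $R>0$ and $F$ is still $n$-convex. Each component of $\Sigma_\delta$ keeps its metric, and its mean curvature now lies strictly between $0$ and $H(\delta)$.

We next modify each collar. Let $\kappa>0$ be a small regular value of $H$, and let $t_\kappa$ be the last time in $[0,\delta]$ at which $H=\kappa$. Then $H'(t_\kappa)>0$, and $t_\kappa\to0$ as $\kappa\to0$. On $t_\kappa<t\leq\delta$ consider
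\[ \tilde\gamma=\frac{H^2}{H^2-\kappa^2}\,u^2dt^2+g_t. \]
Its leaves have mean curvature $(H^2-\kappa^2)^{1/2}$. In \eqref{eq:R}, the terms $P$ and $2u^{-1}\partial_tH$ are the same for $\tilde\gamma$ as for $\gamma$. Hence
\[ R_{\tilde\gamma}=R_\gamma+\kappa^2H^{-2}(H^2+|A|^2)\geq\kappa^2. \]
In the variable $s=\big((t-t_\kappa)/(\delta-t_\kappa)\big)^{1/2}$ the metric is smooth up to $s=0$, and this leaf is totally geodesic. For small $\kappa$, Lemma \ref{lem:glue} joins these collars, with the function $s$, to $X_\delta$. The result is a block $W$. Its bottom metric lies in $\sM_+$ and is close to $g$, so it belongs to $[g]$.

By \eqref{eq:flow} and general position, every loop in $W$ can be deformed into the top $\SS^n$. So $W$ is simply connected, and $\Sigma$ is orientable.
\end{proof}

\section{Optimal extensions in all dimensions}\label{sec:ballast}

To make the growth of volume across a block negligible, we first freeze the geometry near one gradient line. The cost in curvature is paid by a superharmonic peak in the lapse, which exists because $n\geq3$.

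\begin{lemm}[Tube lemma]\label{lem:tube}
Let $n\geq3$. A block can be modified, changing its bottom and top metrics only by isotopies, so that from each component of the bottom there runs a tube $B\times[0,1]$ to the top, on which $f=t$ and $\gamma=\ell^2dt^2+g_B$. Here $B$ is an $n$-ball, $\ell$ is a constant, $g_B$ does not depend on $t$, and the tubes are disjoint.
\end{lemm}

\begin{proof}
We may assume that $P>0$ on the top. By \eqref{eq:flow}, a gradient line runs from each component of the bottom to the top. We work in disjoint neighborhoods of these lines. In each, $\gamma=u^2dt^2+g_t$ in coordinates $(t,x)$, with $t=f\in[0,1]$ and $x$ near $0\in\RR^n$.

\emph{Step 1: a peak in the lapse.} Put $\beta=(n-2)/2$ and
\[ \varrho=\big((g_t)_{ij}(0)\,x^ix^j+\tau^2\big)^{1/2}. \]
The Laplacian of the constant metric $g_t(0)$, applied to $\varrho^{-\beta}$, is at most $-\beta^2\varrho^{-\beta-2}$. It differs from $\cD\varrho^{-\beta}$ by $O(\varrho^{-\beta-1})$. So for small $r_0$,
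\begin{equation}\label{eq:super}
\cD\varrho^{-\beta}\leq-\tfrac12\beta^2\varrho^{-\beta-2}\qquad\text{when }|x|\leq r_0,\ 0<\tau\leq r_0.
\end{equation}
Let $\xi(x)$ be a cutoff equal to $1$ for $|x|\leq r_0$ and supported in $|x|<2r_0$. Replace $u$ by $v=uw$, where $w=1+\eps\xi\varrho^{-\beta}$. This does not change the sign of $H$.

Put $\theta=1-1/w$, and note that $|\partial_tw|\leq C(w-1)$. By \eqref{eq:lapse}, on $|x|\leq r_0$ the term $P$ increases by at least $\beta^2\theta\varrho^{-2}$, while $Q$ changes by at most $C\theta$. Fix $r_0$ so small that the gain is the larger. On $r_0\leq|x|\leq2r_0$ both change by $O(\eps)$, uniformly in $\tau$. So we can fix $\eps>0$ such that, for all $\tau\leq r_0$, we still have $R>0$ everywhere and $P>0$ on the top.

\emph{Step 2: freezing.} For small $r_1$ and $|x|,\tau\leq r_1$ we have $\theta\geq\frac12$, and therefore $P(g_t,v)\geq\frac12\beta^2\varrho^{-2}-C$. Given $\eta\in(0,1)$, choose a logarithmic cutoff $\chi(x)\in[0,1]$, equal to $1$ for $|x|\geq r_1$ and to $0$ on some ball $|x|\leq r_2$, with
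\[ |x||\partial\chi|+|x|^2|\partial^2\chi|\leq\eta. \]
Assume that $\tau\leq r_2$, so that $\varrho$ is comparable to $|x|$ where $d\chi\neq0$. Define a metric $\tilde v^2dt^2+\tilde g_t$ by
\[ \tilde v(t,x)=v(\chi(x)t,x),\qquad(\tilde g_t)_{ij}(x)=(g_{\chi(x)t})_{ij}(x). \]
Its mean curvature at $(t,x)$ is $\chi(x)$ times the previous mean curvature at $(\chi(x)t,x)$. So it is nonnegative, and zero on the bottom.

The derivatives of $g_{ij}$ are bounded, and $|\partial_t^j\partial_x^l\log v|\leq C\varrho^{-l}$ for $j+l\leq2$. So the substitution changes the first $x$ derivatives of $g_{ij}$ and $\log v$ by $O(\eta\varrho^{-1})$, and the second by $O(\eta\varrho^{-2})$. The quantity $P$ is linear in these second derivatives and quadratic in the first. The quantity $Q$ involves only $t$ derivatives and the bounded factor $\tilde v^{-2}$. On $|x|\leq r_1$ we conclude that
\[ \tilde P\geq\big(\tfrac12\beta^2-C\eta\big)\varrho^{-2}-C,\qquad|\tilde Q|\leq C. \]
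Here $\varrho$ is evaluated at $(\chi(x)t,x)$, and $C$ is independent of $r_1$, $\eta$ and $\tau$. Fix $\eta$ and $r_1$ so small that $\tilde P>|\tilde Q|$. We then have a block with the same bottom metric. The same estimate holds for $1-s+s\chi$, $0\leq s\leq1$, in place of $\chi$. At $t=1$ it shows that the new top metric is isotopic to the old one.

\emph{Step 3: flattening the lapse.} On $|x|\leq r_2$ the metric is $v_0(x)^2dt^2+g_0$, and its scalar curvature is $P(g_0,v_0)>0$. As $\tau\downarrow0$, the value $v_0(0)$ tends to infinity while $v_0$ stays bounded on $|x|=r_2$. Fix $\tau$ so that $v_0$ has an interior maximum $x_0$.

Let $\psi$ be $\frac1{n-1}\log(v_0/v_0(x_0))$, cut off on a tiny ball about $x_0$. Since $dv_0(x_0)=0$, we can make $\psi$ arbitrarily small in $C^1$. In the conformal change formula the terms in $\Delta\psi$ cancel, leaving
\[ e^{2\psi}P\big(e^{2\psi}g_0,e^{-(n-1)\psi}v_0\big)=P(g_0,v_0)+O(|\nabla\psi|). \]
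So we may replace $(g_0,v_0)$ by $(e^{2\psi}g_0,e^{-(n-1)\psi}v_0)$ along the whole tube, which makes the lapse constant near $x_0$. The family $s\psi$, $0\leq s\leq1$, gives isotopies of the bottom and top.
\end{proof}

In such a tube $R_{g_B}>0$. If we replace a compact part of $(B,g_B)$ by anything else of positive scalar curvature, we again obtain a block.

\begin{proof}[Proof of Theorem A]
By Theorem \ref{thm:converse}, $\Sigma$ is orientable, $g\in\sM_*$, and $\sM_+(\Sigma)\neq\emptyset$. If $n=2$, then \eqref{eq:P} with $\varphi=1$ and the Gauss--Bonnet theorem show that each component is a sphere. So Theorem \ref{thm:two} applies.

Let $n\geq3$. Apply Lemma \ref{lem:tube} to the block of Theorem \ref{thm:converse}, and let $V$ be the volume of the top minus that of the bottom. In each tube replace $g_B$ by $\phi^{4/(n-2)}g_B$, where $\phi=1+\eps\xi\varrho^{-\beta}$ is built as in Step 1 from the metric $g_B$, with new parameters $r_0$, $\eps$, $\tau$. By \eqref{eq:super}, $\phi$ is superharmonic for $|x|\leq r_0$. Elsewhere it is $1+O(\eps)$ in $C^2$. So for some $\eps_0>0$ the new metric has positive scalar curvature for all $\eps\in[0,\eps_0]$ and $\tau\in(0,r_0]$. The bottom and top therefore change by isotopies.

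Since $\phi^{2n/(n-2)}\geq\eps^{2n/(n-2)}\varrho^{-n}$ near $0$, the added volume tends to infinity as $\tau\downarrow0$ with $\eps=\eps_0$. By continuity it can be any positive number. The same volume is added to the bottom and to the top.

Fix $c>1$. For large $\Lambda$ we can thus give each component $\Sigma_j$ of the bottom the volume $\Lambda c\vol(\Sigma_j,g)$. Rescale the block so that $n$-dimensional volumes are divided by $\Lambda$. Now $\Sigma_j$ has volume $c\vol(\Sigma_j,g)$, and the top has volume
\[ c\vol(\Sigma,g)+V/\Lambda. \]
For $c$ close to $1$ and $\Lambda$ large, the top has $m_P<m$. Theorem \ref{thm:extend} finishes the proof.
\end{proof}

\section{Three-dimensional horizons}\label{sec:three}

For closed orientable three-manifolds, write $Y\Rightarrow Y'$ if there is a block from some metric on $Y$ to some metric on $Y'$. Li and Mantoulidis \cite[Theorem 1.3]{LM} proved that $\sM_+(Y)$ is path connected whenever it is nonempty. By scaling and Lemmas \ref{lem:collar} and \ref{lem:stack}, the relation $\Rightarrow$ is therefore transitive. Note also that a metric in $\sM_+(Y)$ has positive conformal Laplacian, so it is conformal to one of positive scalar curvature.

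\begin{theo}\label{thm:three}
If a closed orientable three-manifold $Y$ admits positive scalar curvature, then $Y\Rightarrow\SS^3$.
\end{theo}

The main step is a block that performs surgery on a regular fiber of a Seifert fibration.

\begin{lemm}[Fiber lemma]\label{lem:fiber}
Let $Y$ carry an effective circle action without fixed points. Suppose that the quotient orbifold $\mathcal O$ is a two-sphere with cone points of orders $\alpha_1,\dots,\alpha_k$, and that it has an orbifold metric $g_{\mathcal O}$ of positive curvature. Then $Y\Rightarrow L_1\#\cdots\#L_k$, where $L_i$ is a lens space with fundamental group of order $\alpha_i$. (For $k=0$ the sum is $\SS^3$.)
\end{lemm}

\begin{proof}
Give $X=\mathcal O\times[0,2]$ the metric $dt^2+(1+\eta t^2)g_{\mathcal O}$, with $\eta>0$ so small that $R_X>0$. The function $t$ is mean convex for $t>0$. Fix a closed disk $D\subset\mathcal O$ without cone points, and a small ball $U$ about a point $p$, with closure in $\Int D\times(\frac14,\frac34)$.

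\emph{Step 1: a local minimum.} Let $r$ be the distance from $p$. Since $\nabla^2r^2$ is twice the metric up to $O(r^2)$, on every two-plane $\Pi$ we have
\[ \tr_\Pi\nabla^2\log(r^2+\tau^2)\geq\frac{4-Cr^2}{r^2+\tau^2}-\frac{4r^2}{(r^2+\tau^2)^2}\geq-C. \]
Let $\xi$ be a cutoff supported in $U$ and equal to $1$ near $p$. For $C'$ large and $\kappa>0$ small, the function
\[ f=e^{C't}+\kappa\,\xi\log(r^2+\tau^2) \]
is $2$-convex on $\overline U$ for all $\tau\in(0,1]$. For small $\tau$ it has a minimum inside $U$. Perturb it in $U$ to be Morse, and let $B$ be a small sublevel ball about a local minimum.

\emph{Step 2: a region that the gradient leaves.} Outside $U$ the gradient lines are vertical, so those that leave $B$ stay in $\Int D\times(\frac14,2]$. As in \eqref{eq:flow}, the line from some $b_0\in\partial B$ reaches $\{t=1\}$. The arrival time $T(b)$ is smooth for $b\in\partial B$ near $b_0$. Choose a bump function $\zeta\geq0$ on $\partial B$, supported near $b_0$ and with maximum slightly above $1$, such that $1$ is a regular value and $\{\zeta\geq1\}$ is a disk. Let $G$ be the union of $B$ and the gradient segments of duration $\zeta(b)T(b)$ that start at points $b\in\partial B$. Then $G$ is a smooth ball, and $\nabla f$ points strictly out of it. Its boundary is transverse to $\{t=1\}$, and $G\cap\{t=1\}$ is a disk. From now on we restrict to $t\leq1$.

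Let $d$ be the signed distance from $G$. Choose $d_0>0$ so small that the shell $\{0\leq d\leq d_0\}$ lies in $\Int D\times(\frac14,1]$, that $d$ is smooth with $\langle\nabla f,\nabla d\rangle>0$ on it, and that $d|_{\{t=1\}}$ has no critical points in it. Put $\Phi=\phi(d)$, where
\[ \phi(0)=0,\quad\phi'>0\text{ on }[0,d_0),\quad\phi=1\text{ on }[d_0,\infty),\quad\phi''\leq-\Lambda\phi'. \]
For example, $\phi'$ can be a multiple of $e^{-\Lambda d}$ times a nonincreasing cutoff. For large $\Lambda$, both $\Phi$ and $\Phi|_{\{t=1\}}$ are superharmonic where they are nonnegative.

\emph{Step 3: the block.} Over $D\times[0,1]$ form the hypersurface $W_\eps$ of Section \ref{sec:merging}. Where $\Phi=1$ it is the product of the base with a circle of radius $\sqrt\eps$. Choose a connection form $\vartheta$ on $Y$ that is flat near $D$. Extend $W_\eps$ by the part of $Y\times[0,1]$ over $(\mathcal O\setminus D)\times[0,1]$, with the metric of $X$ plus $\eps\vartheta^2$. On this part $R=R_X+O(\eps)$. Together with \eqref{eq:thinR}, this shows that $R>0$ everywhere for small $\eps$. The same argument, one dimension lower, shows that the top $\{t=1\}$ has positive scalar curvature.

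Outside the shell the circles have constant length, so the level sets of $f$ have the same mean curvature as in $X$. In particular the bottom is minimal. At a critical point outside the shell, the Hessian has the eigenvalues it has in $X$, any two of which have positive sum, and one more eigenvalue $0$. So $f$ is mean convex there.

Over the shell we use \eqref{eq:thinH} and \eqref{eq:trace}. Where $\Phi\leq\phi_0$, the second term of \eqref{eq:thinH} has trace at least $c/(\phi_0+\eps)$. This dominates the bounded first term once $\phi_0$ and $\eps$ are small. Fix such a $\phi_0$. Where $\Phi\geq\phi_0$, the second term has nonnegative trace. There the unit normal of $W_\eps$ has $X$ component $O(\sqrt\eps)$, so the trace of the first term tends uniformly to $\tr_{\ker df}\nabla_X^2f>0$ as $\eps\downarrow0$. After an affine change of $f$ we have a block.

Its bottom is $Y$. Its top is obtained from $Y$ by replacing a neighborhood of a regular fiber with a solid torus in which the fiber bounds a disk. This manifold is $L_1\#\cdots\#L_k$ \cite{Ray}; the reducing spheres lie over arcs that separate the cone points.
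\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
Let $\sH$ be the class of all $Y$ with $Y\Rightarrow\SS^3$. It contains $\SS^3$. By Perelman's work, a connected closed orientable three-manifold of positive scalar curvature is a connected sum of spherical space forms and copies of $\SS^1\times\SS^2$ (see \cite{Mar}). So four steps suffice.

\emph{Disjoint unions and $\SS^1\times\SS^2$.} For small $\delta$, Lemma \ref{lem:merge} applies with $z\in\RR^2$ to
\[ \Phi=1-|z|^2-\frac\delta{t^2+z_1^2}\qquad\text{and}\qquad\Phi=1-|z|^2-\frac\delta{t^2+|z|^2}, \]
since both fractions are subharmonic. At $t=0$ the set $\{\Phi\geq0\}$ is a pair of disks in the first case and an annulus in the second. So $\SS^3\sqcup\SS^3$ and $\SS^1\times\SS^2$ belong to $\sH$. By transitivity $\sH$ is closed under disjoint unions.

\emph{Connected sums.} Let $Y,Z\in\sH$ be connected. Apply Lemma \ref{lem:tube} to a block from $Y$ to $\SS^3$. Replace $(B,g_B)$ by a connected sum $B\#Z$ of positive scalar curvature \cite{GL}, with either orientation of $Z$. This gives $Y\#Z\Rightarrow Z\Rightarrow\SS^3$.

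\emph{Lens spaces.} We use induction on the order $p\geq2$ of the fundamental group. Write the lens space as a union of two solid tori whose meridians satisfy $|\mu_1\cdot\mu_2|=p$. Choose a class $h$ on the common torus with $h\cdot\mu_1=1$. Then $p'=h\cdot\mu_2$ is prime to $p$, and by adding a multiple of $\mu_1$ to $h$ we arrange that $0<p'<p$. The circle action whose orbits have class $h$ has as quotient a sphere with one cone point of order $p'$, or none if $p'=1$. This orbifold has a rotationally symmetric metric of positive curvature. Lemma \ref{lem:fiber} reduces $p$ to $p'$.

\emph{Spherical space forms.} Each is diffeomorphic to $\SS^3/\Gamma$ with $\Gamma\subset U(2)$ \cite[\S4]{Sco}. The Hopf action descends to it. After we divide by its kernel the action is effective, and the quotient is the round orbifold $\mathbb{CP}^1/\Gamma$. Lemma \ref{lem:fiber} leads to a connected sum of lens spaces, which lies in $\sH$.
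\end{proof}

\begin{proof}[Proof of Theorem B]
For $n\leq3$ Ricci flat metrics are flat, so the conditions say that $\Sigma$ is orientable and $g\in\sM_*$. They are necessary by Theorem \ref{thm:converse}. Conversely, they imply that $\sM_+(\Sigma)\neq\emptyset$. If $n=2$, then $\Sigma$ is a union of spheres and Theorem \ref{thm:two} applies. If $n=3$, then Theorem \ref{thm:three} gives a block from $\Sigma$ to $\SS^3$. Since $\sM_+(\Sigma)$ and $\sM_+(\SS^3)$ are path connected, a large dilation of this block satisfies the hypotheses of Theorem \ref{thm:extend}.
\end{proof}

\appendix

\section{Horizons are never Ricci flat}

The following lemma was used in the proof of Lemma \ref{lem:cmc}. It does not assume that the Ricci flat metric is stable or has special holonomy.

\begin{lemm}\label{lem:ricci}
Let $\Sigma$ be closed and connected. Suppose that $u^2dt^2+g_t$ is a smooth metric on $\Sigma\times[0,\delta_0]$ with $R\geq0$, whose leaves have constant mean curvature $H(t)$ with $H(0)=0$. If $g_0$ is Ricci flat, then $H(t)\leq0$ for all small $t$.
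\end{lemm}

\begin{proof}
Let $\lambda(g)$ be Perelman's functional, the least eigenvalue of $-4\Delta_g+R_g$. We use the following facts from \cite[\S2]{Has}. At the Ricci flat metric $g_0$, both $\lambda$ and its first variation vanish. The second variation in the direction $h$ is a positive multiple of $\int\langle h_0,\Delta_Lh_0\rangle$, where $\Delta_L=\Delta+2\operatorname{Rm}$ and $h_0$ is the $L^2$ orthogonal projection of $h$ to the divergence free tensors. It is therefore at most $C\|h\|_{L^2}^2$. The third variation is $O(\|h\|_{C^{2,\alpha}}^3)$, uniformly near $g_0$.

Take $h=g_t-g_0$. It is bounded in every Sobolev norm, so for large $l$ interpolation gives
\[ \|h\|_{C^{2,\alpha}}^3\leq C\|h\|_{W^{l,2}}^3\leq C\|h\|_{L^2}^2\|h\|_{W^{3l,2}}\leq C\|h\|_{L^2}^2. \]
Put $I(t)=\int_0^t\|A_s\|_{L^2}^2\,ds$. Taylor's formula and the Cauchy--Schwarz inequality give, for small $t$,
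\[ \lambda(g_t)\leq C\|g_t-g_0\|_{L^2}^2\leq CtI(t). \]

By \eqref{eq:R}, $2H'/u+|A|^2\leq P$. Multiply by $\varphi_t^2$, where $\varphi_t>0$ is the normalized eigenfunction for $\lambda(g_t)$, and use \eqref{eq:P}. This gives
\[ H'(t)\int2u^{-1}\varphi_t^2+\int\varphi_t^2|A|^2\leq\lambda(g_t)\leq CtI(t). \]
The functions $u$ and $\varphi_t$ are bounded between positive constants, so $H'+cI'\leq CtI$ for some $c>0$. Integrating, $H(t)\leq(Ct^2-c)I(t)\leq0$ for small $t$.
\end{proof}

\end{document}
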